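# Cusp forms and the Haase–McAllister conjecture on period collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haase and McAllister conjectured that a rational polytope with polynomial Ehrhart function can be cut up and rearranged, by unimodular maps, into integral simplices. We disprove this in every dimension n ≥ 2, even when irrational cuts are allowed. The obstruction is a Dehn invariant built from cusp forms of weight 2. In the plane we prove that it is the only obstruction. Consequently, the conjecture holds for all polygons of denominator d exactly when d ≤ 10 or d = 12.

## 1. Introduction

Put $G_n=\mathrm{GL}_n(\mathbb Z)\ltimes\mathbb Z^n$ and $\operatorname{ehr}_P(t)=|tP\cap\mathbb Z^n|$. Two subsets of $\mathbb R^n$ are *equidecomposable* if they are finite disjoint unions $\bigsqcup T_i$ and $\bigsqcup g_iT_i$, with $T_i$ relatively open simplices and $g_i\in G_n$. They are *rationally equidecomposable* if the $T_i$ can be chosen rational. Equidecomposable sets have the same Ehrhart function.

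An *integral complex* is a finite disjoint union of relatively open integral simplices. Its Ehrhart function is a polynomial. Haase and McAllister proposed that this explains every collapse of an Ehrhart quasi-polynomial to a polynomial.

**Conjecture** [HM, Conjecture 3.2]. *A rational polytope with polynomial Ehrhart function is equidecomposable with an integral complex.*

More generally, they conjectured that a polytope of minimum quasi-period $N$ is equidecomposable with a disjoint union of open simplices of denominator at most $N$. They also asked for a Dehn invariant in this setting [HM, Problem 4.5].

### Previous results

The conjecture holds for the McAllister–Woods triangles [MW] and for Stanley's pyramid [HM]. Kasprzyk and Wormleighton [KW] used mutations to explain period collapse for duals of Fano polygons.

*Integral* polytopes with equal Ehrhart polynomials are always equidecomposable. This is due to Greenberg [Gr] in dimension 2, to Erbe, Haase and Santos [EHS] in dimension 3, and to Liu, Tang and Tao [LTT] in all dimensions.

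Turner and Wu [TW1] found rational triangles with equal Ehrhart functions that are not rationally equidecomposable. Those Ehrhart functions are not polynomials, so the examples do not decide the conjecture. Their criterion for rational equidecomposability of polygons [TW2] involves an infinite family of conditions. To my knowledge, the conjecture was open in every dimension $n\ge2$.

### New results

**Theorem A.** *The triangle*
$$T=\operatorname{conv}\{(0,0),\ (1,0),\ (801/11,\,190)\}$$
*has $\operatorname{ehr}_T(t)=95t^2+t+1$. For every $n\ge2$, the polytope $T\times[0,1]^{n-2}$ is not equidecomposable with an integral complex. The generalized conjecture also fails, for every $N\ge1$ and $n\ge2$.*

A *pseudo-integral polygon* (PIP) is a convex rational polygon with polynomial Ehrhart function. Let $\mathcal S_m$ be the real vector space of weight 2 cusp forms on $\Gamma_1(m)$ with real Fourier coefficients. Section 2 attaches an invariant $D_f$ to each $f\in\mathcal S_m$. For a rational polygon,
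$$D_f(P)=\sum_x\operatorname{Re}\int_{u_x}^{v_x}f(z)\,dz .$$
Here $x$ runs over the vertices of denominator $m$, and $u_x,v_x\in\mathbb P^1(\mathbb Q)$ are the edge directions at $x$ in suitable coordinates.

**Theorem B.** *Let $P$ and $Q$ be PIPs.*

1. *$P$ is equidecomposable with an integral complex if and only if $D_f(P)=0$ for all $m\ge2$ and all $f\in\mathcal S_m$.*
2. *$P$ and $Q$ are equidecomposable if and only if $\operatorname{ehr}_P=\operatorname{ehr}_Q$ and $D_f(P)=D_f(Q)$ for all such $f$.*

*In both cases the pieces can be chosen rational.*

These are finitely many conditions, since only the denominators of the vertices matter.

**Theorem C.** *For each nonzero $f\in\mathcal S_m$ there is a PIP $P$ of denominator $m$ with $D_f(P)\neq0$. The conjecture holds for all PIPs of denominator $d$ if and only if $d\le10$ or $d=12$.*

### Method

The starting point is McAllister's construction of polytopes with prescribed Ehrhart periods [Mc]. He computes modulo integral polytopes and pairs a piece with a *complement* whose periodic part cancels it. He then takes products with integral polytopes and glues the pieces to an integral core.

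We carry out this calculus with scissors classes in place of quasi-polynomials (Section 4). His cyclic polytopes are not needed. The counterexamples are collections of pieces whose periodic parts cancel but whose scissors classes do not.

The link between subdivisions of cones and Manin's modular symbols [Ma] appears in other settings in [BG] and [KPT]. The cancellation argument in Section 6 adapts ideas from [Zy] and [LTT].

We use Ehrhart–Macdonald and Stanley reciprocity and the cotangent formula for Dedekind sums [BR]. We also use basic facts about modular curves [DS], including that $X_1(m)$ has genus zero exactly when $m\le10$ or $m=12$. Finally, we need the following case of Okada's theorem.

**Theorem** [Ok]. *Let $m\ge3$, and let $a$ run over representatives of $(\mathbb Z/m)^\times/\pm1$. The numbers $\cot(\pi a/m)$ are linearly independent over $\mathbb Q$. So are the numbers $\sin^{-2}(\pi a/m)$.*

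## 2. The Dehn invariants

Fix $m\ge2$. The *label* of $(a,b)\in\mathbb Z^2$ is $\chi(a,b)=b\bmod m$. Put
$$\Gamma^\pm=\{g\in\mathrm{GL}_2(\mathbb Z):\chi\circ g=\chi\},\qquad \Gamma=\Gamma^\pm\cap\mathrm{SL}_2(\mathbb Z)=\Gamma_1(m).$$
The group $\Gamma^\pm$ is generated by $\Gamma$ and $\rho=\operatorname{diag}(-1,1)$.

A *chart of level $m$* is an affine map $\tau:\mathbb R^n\to\mathbb R^2$ with $\tau(\mathbb Z^n)=\chi^{-1}(1)$. Its *centre* is the rational flat $\tau^{-1}(0)$, of codimension 2. Two charts with the same centre differ by an element of $\Gamma^\pm$.

The linear part $\tau_0$ maps $\mathbb Z^n$ onto $\ker\chi$. If $\tau(y)=0$ and $ky\in\mathbb Z^n$, then $k\tau(0)\in\ker\chi$, so $m\mid k$. Thus every rational point of a centre has denominator divisible by $m$.

For $n=2$ the map $\tau_0$ is injective, so the centre has denominator exactly $m$. All points of denominator $m$ occur, since they form a single $G_2$-orbit.

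A *symbol of level $m$* is a real function $\Phi$ on the rational lines through $0\in\mathbb R^2$ such that
$$\Phi(g\ell)=\det(g)\Phi(\ell)+e(g)\qquad(g\in\Gamma^\pm),\tag{1}$$
with $e(g)$ independent of $\ell$. We write $\Phi(u)$ for $\Phi(\mathbb Ru)$.

The map $z\mapsto-\bar z$ induces an involution $\iota$ of $X=X_1(m)$. The map $f\mapsto\operatorname{Re}(f\,dz)$ identifies $\mathcal S_m$ with the $(-1)$-eigenspace of $\iota$ on $H^1(X;\mathbb R)$, whose dimension is the genus of $X$. In particular,
$$\Phi_f(a,b)=\operatorname{Re}\int_{i\infty}^{a/b}f(z)\,dz$$
is a symbol.

**Proposition 1.** *For each symbol $\Phi$ and each $n\ge2$ there is a finitely additive, $G_n$-invariant real function $D_\Phi$ on all bounded polyhedral subsets of $\mathbb R^n$, rational or not. It vanishes on sets of dimension less than $n$. For a rational $n$-polytope $P$,*
$$D_\Phi(P)=\sum_R\operatorname{vol}(R)\,\bigl(\Phi(v_R)-\Phi(u_R)\bigr).\tag{2}$$
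*The sum is over the faces $R$ whose affine hull is the centre of a chart $\tau$ of level $m$. Near $0$, the polygon $\tau(P)$ is the sector from $u_R$ counterclockwise to $v_R$. Volume is normalized by the lattice of integer vectors parallel to $R$, and a point has volume 1.*

We write $D_f$ for $D_{\Phi_f}$.

*Proof.* **Step 1: irrational directions.** We extend $\Phi$ to a function $\Psi$ on $\mathbb R^2\setminus\{0\}$ satisfying $\Psi(gv)=\det(g)\Psi(v)+e(g)$. On each line it will have the form $\Psi(sv)=\Psi(v)+\kappa\log|s|$. On rational lines we put $\Psi=\Phi$.

By (1), $g\cdot t=\det(g)t+e(g)$ defines an affine action of $\Gamma^\pm$ on $\mathbb R$, and $e$ is a homomorphism on $\Gamma$.

Let $\mathbb Rv$ be an irrational line. Its stabilizer in $\Gamma$ acts on it by a character $\mu$. Since $\mu+\mu^{-1}\in\mathbb Z$, the image of $\log|\mu|$ is discrete. If $\mu(g)=\pm1$, the rational matrix $g\mp I$ kills an irrational line, so $g=\pm I$ and $e(g)=0$. Hence $e=\kappa\log|\mu|$ on the stabilizer, for some $\kappa$.

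Put $\Psi_0(sv)=\kappa\log|s|$ on one irrational line from each $\Gamma$-orbit, and extend $\Gamma$-equivariantly. Then $\Psi(v)=\frac12\bigl(\Psi_0(v)+\rho\cdot\Psi_0(\rho v)\bigr)$ has the required properties.

**Step 2: definition.** Let $P$ be any $n$-polytope, let $\tau$ be a chart with centre $L$, and let $F$ be a facet with $L\subset\operatorname{aff}F$. Choose $v$ spanning the line $\tau(\operatorname{aff}F)$ so that $\tau(P)$ lies to its left. Let $V_F(s)$ be the normalized $(n-2)$-volume of $F\cap\tau^{-1}(sv)$.

The function $V_F$ is compactly supported and piecewise polynomial. Its distributional derivative $dV_F$ therefore consists of finitely many atoms and a bounded density, and
$$\nu(F,L)=\int_{s\ne0}\Psi(sv)\,dV_F(s)$$
converges. It does not depend on the length of $v$. Replacing $v$ by $-v$ would change its sign.

The mass of $dV_F$ on $\{s\neq0\}$ is $V_F(0^-)-V_F(0^+)$. Since $V_F$ is continuous on its support, this mass vanishes unless $L$ is the affine hull of a face $R$ of $P$. In that case exactly two facets have $L$ in their affine hull. Their masses are $-\operatorname{vol}R$ on the side $u_R$ and $+\operatorname{vol}R$ on the side $v_R$. So for fixed $L$ the masses always sum to zero.

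Replacing $\tau$ by $g\tau$ changes $\nu(F,L)$ by $\det(g)e(g)$ times the mass. Hence $\sum_F\nu(F,L)$ does not depend on the chart. Define
$$D_\Phi(P)=\sum_L\sum_F\nu(F,L).$$

This sum is finite. An irrational hyperplane contains at most one rational flat of codimension 2. If $\operatorname{aff}F$ is rational, then $\Psi(sv)$ is constant in $s$, so only affine hulls of faces contribute. This also proves (2). Invariance holds because $G_n$ permutes the charts.

**Step 3: additivity.** Suppose that $\sum n_i1_{P_i}=0$ almost everywhere. Fix a chart with centre $L$ and a hyperplane $H\supset L$.

The jump of $\sum n_i1_{P_i}$ across $H$ is $\sum\pm n_i1_{F_i}$. Here $F_i$ is the facet of $P_i$ in $H$, if there is one, and the sign records the side on which $P_i$ lies. This jump vanishes almost everywhere on $H$. By Fubini's theorem, $\sum\pm n_iV_{F_i}=0$ almost everywhere when a common $v$ is used. Therefore $\sum n_i\nu(F_i,L)=0$.

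Summing over $H$ and $L$ gives $\sum n_iD_\Phi(P_i)=0$. So $D_\Phi$ extends additively to polyhedral sets, ignoring lower-dimensional pieces. ∎

Two consequences of (2) will be used.

* $D_\Phi$ vanishes on rational simplices of denominator less than $m$, and hence on integral complexes.
* If every edge line of a rational polygon $P$ contains a lattice point, then
$$D_\Phi(P\times[0,1]^{n-2})=D_\Phi(P).\tag{3}$$
Indeed, every codimension 2 face other than the faces (vertex) × (cube) has a lattice point in its affine hull.

## 3. The counterexample

For $S\subset\mathbb R^2$ put $E_S(z)=\sum_{t\ge1}\operatorname{ehr}_S(t)z^t$, and let $\zeta_m=e^{2\pi i/m}$. When $E_S$ has at most a simple pole at $\zeta_m$, put
$$\sigma_m(S)=\lim_{z\to\zeta_m}(1-z^m)E_S(z).$$
A *cap of level $m$* is a point, segment or triangle with one vertex $x$ of denominator $m$ and all other vertices integral.

**Lemma 2.** *Let $S$ be such a cap, let $\tau$ be a chart centred at $x$, and let $C$ be the cone spanned by $\tau(S)$. The poles of $E_S$ other than 1 are simple and are $m$-th roots of unity. Moreover, $\sigma_m(S)$ is the value at $(1,\zeta_m)$ of the rational function $\sum_{(a,b)\in C\cap\mathbb Z^2}z_1^az_2^b$.*

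*Proof.* The cone over $S$ in $\mathbb R^3$ is spanned by $(mx,m)$ and the vectors $(p,1)$, where $p$ runs over the other vertices. Hence
$$1+E_S(z)=\frac{h(z)}{(1-z^m)(1-z)^{\dim S}},$$
where $h$ counts the lattice points of the half-open fundamental parallelepiped by height.

The map $(y,t)\mapsto\tau_0(y)+t\tau(0)$ sends $\mathbb Z^3$ onto $\mathbb Z^2$ with kernel $\mathbb Z(mx,m)$. It turns height modulo $m$ into label. It maps the points counted by $h$ bijectively onto the lattice points of the half-open parallelepiped spanned by the $\tau(p)$. Both quantities therefore equal $h(\zeta_m)/(1-\zeta_m)^{\dim S}$. ∎

### The Ehrhart function of T

Take $m=11$ and
$$\tau(y_1,y_2)=(-2090y_1+801y_2,\ \ 1-6831y_1+2618y_2).$$
The linear part has determinant 11, and its second row is divisible by 11. So $\tau$ is a chart.

Put $v_0=(0,1)$, $v_1=(-1,-3)$ and $v_{j+1}=4v_j-v_{j-1}$. Then
$$v_2=(-4,-13),\quad v_3=(-15,-49),\quad v_4=(-56,-183),\quad v_5=(-209,-683).$$
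We have $\tau(T)=\operatorname{conv}(0,v_0,10v_5)$. Since $\det(v_j,v_{j+1})=1$, the $v_j$ divide the cone spanned by $\tau(T)$ into five unimodular cones. Their labels are
$$a_0,\dots,a_5=1,\,8,\,9,\,6,\,4,\,10,\qquad\text{so that }a_{j+1}\equiv-3a_j\pmod{11}.$$

Put $c_j=\cot(\pi a_j/11)$ and $q_j=(1-\zeta_{11}^{a_j})^{-1}=(1+ic_j)/2$. By Lemma 2,
$$\sigma_{11}(T)=\sum_{j=0}^4q_jq_{j+1}-\sum_{j=1}^4q_j=\frac14\Bigl(-3+i(c_0+c_5)-\sum_{j=0}^4c_jc_{j+1}\Bigr).$$
Here $c_5=-c_0$. The residues $\pm a_0,\dots,\pm a_4$ are all the nonzero residues modulo 11, so
$$-\sum_{j=0}^4c_jc_{j+1}=\frac12\sum_{a=1}^{10}\cot\frac{\pi a}{11}\cot\frac{3\pi a}{11}=22\,s(3,11)=3.$$
The last step uses the value of the Dedekind sum, $s(3,11)=2(45-7-35+27+3)/484=3/22$.

Thus $\sigma_{11}(T)=0$. Since $E_T\in\mathbb Q(z)$, it has no pole at any primitive 11th root of unity. Hence $\operatorname{ehr}_T$ is a polynomial. The triangle has area 95 and edges of lattice lengths $1$, $1/11$ and $10/11$. Pick's formula for the dilates $11kT$ now gives $\operatorname{ehr}_T(t)=95t^2+t+1$.

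### A symbol of level 11

Define $\psi$ on $\mathbb P^1(\mathbb F_{11})$ by
$$\psi(3)=\psi(4)=1,\qquad\psi(7)=\psi(8)=-1,\qquad\psi=0\text{ elsewhere}.$$
Then
$$\psi(1/r)=\psi(r),\qquad\psi(-r)=-\psi(r),\qquad\psi(r)=\psi(1+r)+\psi(1+1/r).$$
By the first identity, the last one need only be checked at $r=0,1,2,3,5,7,10$. There $(1+r,1+1/r)$ equals $(1,\infty)$, $(2,2)$, $(3,7)$, $(4,5)$, $(6,10)$, $(8,9)$, $(0,0)$ respectively.

The Farey complex has the rational lines as vertices, and a triangle $\{u,u+v,v\}$ for each basis $u,v$ of $\mathbb Z^2$. It is simply connected. When $\det(u,v)=1$, give the edge from $\mathbb Ru$ to $\mathbb Rv$ the value $\psi(\chi(v)/\chi(u))$. The three identities show that this is a 1-cocycle. So there is a function $\Phi$ with
$$\Phi(v)-\Phi(u)=\psi\bigl(\chi(v)/\chi(u)\bigr)\qquad\text{whenever }\det(u,v)=1.$$
Each $g\in\Gamma^\pm$ multiplies the cocycle by $\det g$, so $\Phi$ is a symbol. By (2) and (3),
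$$D_\Phi(T\times[0,1]^{n-2})=\Phi(v_5)-\Phi(v_0)=5\psi(-3)=-5\neq0 .$$

This polytope has Ehrhart polynomial $(95t^2+t+1)(t+1)^{n-2}$, so the conjecture is false in dimension $n$. The last sentence of Theorem A is proved at the end of the next section.

## 4. Complements and gluing

From now on we work in the plane and write $G=G_2$. Let $K$ be the abelian group generated by the bounded rational polyhedral sets, subject to $[A\sqcup B]=[A]+[B]$ and $[gA]=[A]$. Let $\overline K$ be its quotient by the classes of integral simplices. We write $[x,p,q]$ and $[x,p]$ for the classes of closed triangles and segments.

Let $M_m\subset\overline K$ be generated by the caps of level $m$. Put $M=\sum_mM_m$ and $M_{<m}=\sum_{d<m}M_d$, with $M_1=0$.

The maps $\sigma_d$ for $d\ge2$, and the maps $D_f$, are homomorphisms on $M$. On $M_m$, the map $\sigma_d$ vanishes unless $d\mid m$, and $D_f$ vanishes unless $f$ has level $m$. A set whose class lies in $M$ has polynomial Ehrhart function if and only if every $\sigma_d$ vanishes on it.

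### Sectors

Fix a point $x$ of denominator $m$ and a chart centred at $x$. The chart identifies the stabilizer of $x$ in $G$ with $\Gamma^\pm$. We measure angles in the chart.

Call $\alpha\in\mathbb R$ *admissible* if the ray from $x$ at angle $\alpha$ contains a lattice point. Equivalently, in the chart the ray has a primitive generator whose label is a unit. We call this unit the label of $\alpha$. Admissible angles are dense.

For admissible $\alpha<\beta<\alpha+\pi$, choose lattice points $p,q$ on the two rays. Define in $\overline K$
$$o=[x],\qquad r(\alpha)=[x,p]-o,\qquad\langle\alpha,\beta\rangle=[x,p,q]-[x,q].$$
Changing $p$ or $q$ changes these only by integral triangles, segments and points, so they are well defined.

If a third admissible ray lies between the two, choose a lattice point on it beyond the segment $pq$. Comparing the two triangulations of the resulting quadrilateral shows that $\langle\ ,\ \rangle$ is additive. It therefore extends to all pairs of admissible angles so that $\langle\alpha,\beta\rangle+\langle\beta,\delta\rangle=\langle\alpha,\delta\rangle$.

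An integral segment through $x$ gives $o+r(\alpha)+r(\alpha+\pi)=0$. An integral triangle with that segment as a side gives $\langle\alpha,\alpha+\pi\rangle=-o-r(\alpha+\pi)$. Hence
$$\langle\alpha,\alpha+\pi\rangle=r(\alpha),\qquad\langle\alpha,\alpha+2\pi\rangle=-o,\qquad[x,p,q]=\langle\alpha,\beta-\pi\rangle.\tag{4}$$
In particular, the classes $\langle\alpha,\beta\rangle$ generate $M_m$.

The reflection $\rho$ sends $\alpha$ to $\pi-\alpha$. Applying it to a half-open triangle gives
$$\langle\alpha,\beta\rangle=\langle\pi-\beta,\pi-\alpha\rangle-r(\pi-\beta)+r(\pi-\alpha)=\langle-\beta,-\alpha\rangle.\tag{5}$$

Let $\alpha,\beta$ have labels $a,b$. Lemma 2 gives $\sigma_m(o)=1$ and $\sigma_m(r(\alpha))=-\frac12+\frac i2\cot(\pi a/m)$. By Stanley reciprocity, complex conjugation exchanges the values of $\sigma_m$ on the two half-open versions of a sector. These versions differ by $r(\alpha)-r(\beta)$, so
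$$\operatorname{Im}\sigma_m\langle\alpha,\beta\rangle=\tfrac14\bigl(\cot(\pi a/m)-\cot(\pi b/m)\bigr).\tag{6}$$
By additivity, (5) and (6) hold for all admissible pairs.

### Shears

Let $\widetilde\Gamma$ be the group of all lifts to $\mathbb R$ of the action of $\Gamma$ on rays. It is a central extension of $\Gamma$ by the group generated by $\omega:\alpha\mapsto\alpha+2\pi$.

Since $\langle\gamma\alpha,\gamma\beta\rangle=\langle\alpha,\beta\rangle$, the formula
$$\theta(\gamma)=\langle\alpha,\gamma\alpha\rangle$$
is independent of $\alpha$ and defines a homomorphism $\theta:\widetilde\Gamma\to M_m$. We have $\theta(\omega)=-o$. Also, $D_f(\theta(\gamma))$ is the period of $\operatorname{Re}(f\,dz)$ along the loop in $X$ defined by $\gamma$.

Positively oriented bases of $\mathbb Z^2$ with the same labels are $\Gamma$-equivalent. A primitive vector $u$ whose label $a$ is a unit extends to such a basis $(u,w)$ with $\chi(w)=0$. Hence $\widetilde\Gamma$ is transitive on the admissible angles with a given label.

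A *shear* is a nontrivial unipotent element of $\Gamma$. We identify it with its lift that has fixed points. Its *axis* is its fixed line, and its *label*, defined up to sign, is that of a primitive vector on the axis. Every $D_f\circ\theta$ vanishes on shears, by (1) applied to the axis.

For $(u,w)$ as above, let $\gamma_a$ be the shear $u\mapsto u+w$, $w\mapsto w$. Every shear of label 0 is conjugate to a power of some $\gamma_a$, with $a\in(\mathbb Z/m)^\times/\pm1$. Lemma 2, applied to the cone spanned by $u$ and $u+w$, gives
$$\sigma_m(\theta(\gamma_a))=\frac{\zeta_m^a}{(1-\zeta_m^a)^2}=-\frac1{4\sin^2(\pi a/m)}.\tag{7}$$

**Lemma 3.** *If a shear $\gamma$ has label $a\ne0$, then $\theta(\gamma)\in M_{<m}$. If $a$ is a unit, then $\theta(\gamma)=0$.*

*Proof.* If $a$ is a unit, take $\alpha$ on the axis.

In general, let $w$ be a primitive vector on the axis with label $a$. Put $d=\gcd(a,m)<m$, and choose $k$ with $ka\equiv d\pmod m$. The point $x'=\tau^{-1}(kw/d)$ is fixed by $\gamma$. Its denominator divides $d$, because $\tau_0(dx')=kw-d\tau(0)\in\ker\chi$.

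Take a lattice point $p$ off the axis and put $p'=\gamma p$. After exchanging $p$ and $p'$ if necessary, $x,x',p',p$ are the vertices of a trapezoid in cyclic order. Its two triangulations give
$$[x,x',p']+[x,p,p']-[x,p']=[x,x',p]+[x',p,p']-[x',p].$$
The shear shows that $[x,x',p']=[x,x',p]$ and $[x,p']=[x,p]$. Hence $\pm\theta(\gamma)=[x',p,p']-[x',p]\in M_{<m}$. ∎

### Realizing classes by polygons

The next lemma is our version of the construction in [Mc].

**Lemma 4.** *Every element of $M_{m_1}+\dots+M_{m_s}$ is the class of a convex polygon whose vertices have denominators in $\{1,m_1,\dots,m_s\}$ and whose edges each have an integral endpoint.*

*Proof.* **Complements.** We first show that every $\langle\alpha,\beta\rangle$ is a sum of closed triangular caps with positive coefficients. In particular, this holds for the negative of a cap.

Choose two shears with unit labels and distinct axes, both moving angles downward. Their product $\gamma$ lowers every angle strictly, and $\theta(\gamma)=0$. For large $k$ we therefore have $\gamma^k\beta<\alpha$ and $\langle\alpha,\beta\rangle=\langle\alpha,\gamma^k\beta\rangle$. Divide the descent from $\alpha$ to $\gamma^k\beta$ into admissible steps shorter than $\pi$. By (4), each step is the class of a closed triangular cap.

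**Gluing.** Let $\operatorname{conv}(x_j,p_j,q_j)$, for $1\le j\le k$, be triangular caps with $p_j,q_j$ integral. Apply elements of $G$ so that $x_j-p_j$ and $q_j-x_j$ have positive first coordinates, and the first of these vectors has the smaller slope.

The maps $(y_1,y_2)\mapsto(y_1,y_2+ly_1)$ let us arrange that all $2k$ slopes increase in order. Integer translations then give $q_j=p_{j+1}$. Now $p_1,x_1,p_2,\dots,x_k,q_k$ is a convex chain. Its convex hull is the integral core $\operatorname{conv}(p_1,\dots,p_k,q_k)$ with the caps attached along integral edges. Its class is the sum of the classes of the caps. ∎

**Proof of the first assertion of Theorem C.** Let $0\ne f\in\mathcal S_m$. Some period of $\operatorname{Re}(f\,dz)$ is nonzero, so $D_f(\theta(\gamma))\ne0$ for some $\gamma$.

By (6), $\sigma_m(\theta(\gamma))$ lies in the real subfield of $\mathbb Q(\zeta_m)$. By Okada's theorem, the numbers (7) form a $\mathbb Q$-basis of that field. So we can add a combination of the $\theta(\gamma_a)$ to a positive multiple of $\theta(\gamma)$ and obtain $\xi\in M_m$ with $\sigma_m(\xi)=0$ and $D_f(\xi)\ne0$.

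For every $d\ge2$, the set $\sigma_d(M_d)$ spans $\mathbb Q(\zeta_d)$ over $\mathbb Q$. For $d=2$ use $o$. For $d\ge3$ use (7), the elements $2r(\alpha)+o$, and Okada's theorem.

Go through the divisors $1<d<m$ of $m$ in decreasing order. At each one, multiply $\xi$ by a positive integer and add an element of $M_d$ so that $\sigma_d(\xi)=0$. This preserves the conditions already obtained.

We end with $\xi\in\sum_{d\mid m}M_d$ on which every $\sigma_d$ vanishes and $D_f$ does not. Lemma 4 realizes $\xi$ by a PIP. Its denominator is exactly $m$, since $D_f(\xi)\neq0$. ∎

**End of the proof of Theorem A.** Given $N$, take $m>\max(N,12)$, a nonzero $f\in\mathcal S_m$, and $\xi$ as above. Apply Lemma 4 to the sum of $\xi$ and the class of a point of denominator $N$.

The Ehrhart function of the resulting polygon $P$ is a polynomial plus the indicator function of $N\mid t$. So $P\times[0,1]^{n-2}$ has minimum quasi-period $N$. By (3), $D_f$ is nonzero on it. But $D_f$ vanishes on all simplices of denominator at most $N$. ∎

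## 5. There are no other invariants

**Proposition 5.** *If $\xi\in M$ is killed by every $\sigma_m$ and every $D_f$, then $\xi=0$.*

A topological lemma will exclude torsion. Suppose $m\ge5$. Traces in $\Gamma$ are congruent to 2 modulo $m$, so $\Gamma$ has no torsion and no element of trace $-2$. Thus $\Gamma$ is the fundamental group of $X$ minus its cusps, and the loops around the cusps are the primitive shears.

Let $\mathcal Z$ be the set of the $\varphi(m)/2$ cusps of label 0. Their loops are the $\gamma_a^{\pm1}$. Put $Y=X\setminus\mathcal Z$. It is preserved by $\iota$.

**Lemma 6.** *For $m\ge5$, every $\iota$-invariant class in $H_1(Y;\mathbb Z)$ has the form $y+\iota y$ with $y\in H_1(Y;\mathbb Z)$.*

*Proof.* The fixed set of $\iota$ in $X$ is a nonempty disjoint union of circles. We first show that each circle meets $\mathcal Z$.

A non-cuspidal point of the circle lifts to a point of the upper half-plane fixed by some $g\in\Gamma^\pm$ of determinant $-1$, acting antiholomorphically. Such a $g$ has trace 0. So there are primitive vectors $u,v$ with $gu=u$ and $gv=-v$. The circle contains the image of the geodesic from $u$ to $v$, together with its two cusps.

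We have $2\chi(v)=0$. If $\chi(v)=0$ we are done, so assume that $\chi(v)=m/2$. Then $u,v$ is a basis. Otherwise $w=(u+v)/2$ would be integral, giving $\chi(v)=\chi(w-gw)=0$.

Since $\chi(u)$ is prime to $m/2$, one of $u$ and $u+v$ has a unit label. Call it $u'$, and choose $k$ with $\chi(v+ku')=0$. The two reflections that fix $u'$ and negate $v$ or $v+ku'$ both lie in $\Gamma^\pm$. They give fixed arcs from $v$ to $u'$ and from $u'$ to $v+ku'\in\mathcal Z$. This proves the claim.

The fixed set $F$ in $Y$ is therefore a nonempty disjoint union of arcs. Remove an invariant union of small discs around $\mathcal Z$, and triangulate equivariantly. The relative chain complex of $(Y,F)$ consists of free modules over the group ring of $\{1,\iota\}$. Since $H_2(Y)=H_1(F)=0$, its homology lies in degree 1 only. Hence $H_1(Y,F)$ has zero Tate cohomology. In particular, each of its invariant elements has the form $y+\iota y$.

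Now let $h\in H_1(Y)\subset H_1(Y,F)$ be invariant, and write $h=y+\iota y$. In the free abelian group $H_0(F)$ we have $0=\partial h=2\partial y$. So $\partial y=0$ and $y\in H_1(Y)$. ∎

*Proof of Proposition 5.* By induction on the largest level, it suffices to prove the following statement: if $\xi\in M_m$ is killed by $\sigma_m$ and by $D_f$ for all $f\in\mathcal S_m$, then $\xi\in M_{<m}$.

**Step 1: $\xi$ lies in $\theta(\widetilde\Gamma)$.** Modulo $\theta(\widetilde\Gamma)$, the class $\langle\alpha,\beta\rangle$ depends only on the labels $a,b$. So $(a)-(b)\mapsto\langle\alpha,\beta\rangle$ defines a surjection from the formal sums of units of total degree zero onto $M_m/\theta(\widetilde\Gamma)$. For $m=2$ its domain is zero, and we are done.

Let $m\ge3$. Negating an angle negates its label. By (5), the surjection therefore kills $(a)+(-a)-(b)-(-b)$. Let $\sum n_a(a)$ map to the class of $\xi$. By (6), $\sum n_a\cot(\pi a/m)=0$. Okada's theorem gives $n_a=n_{-a}$, so $\sum n_a(a)$ lies in the kernel. This proves Step 1.

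Let $\Lambda$ be the abelianization of $\widetilde\Gamma$ modulo the shears of nonzero label. By Lemma 3, $\theta$ induces a map $\Lambda\to M/M_{<m}$, and $\sigma_m\theta$ and $D_f\theta$ are defined on $\Lambda$. Choose $h\in\Lambda$ mapping to the class of $\xi$. We must show that $\theta(h)=0$.

**Step 2: the case $m\le4$.** Here $\Gamma$ is generated by the shears
$$U_0=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad U_1=\begin{pmatrix}1&0\\-m&1\end{pmatrix},$$
of labels 0 and 1. Each lowers angles by an amount in $[0,\pi)$. Put $g=U_0U_1\in\widetilde\Gamma$.

Following the ray $(0,1)$ shows that $g^4=\omega^{-1}$ for $m=2$, and that $g^3=\omega^{-1}$ for $m=3$. For $m=4$, $g$ negates $(1,2)$, so $g^2$ is $\omega^{-1}$ times a shear of label 2.

In each case $U_0$ generates $\Lambda$. By (7), $\sigma_m\theta$ is injective on $\Lambda$, so $h=0$.

**Step 3: the case $m\ge5$.** Let $\Lambda_0\subset\Lambda$ be generated by $\omega$ and the $\gamma_a$. Then
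$$\Lambda/\mathbb Z\omega=H_1(Y;\mathbb Z),\qquad\Lambda/\Lambda_0=H_1(X;\mathbb Z).$$
The loops around $\mathcal Z$ sum to zero in $H_1(Y)$, so one $\gamma_a$ is redundant as a generator of $\Lambda_0$. Thus $\Lambda_0$ is generated by $\varphi(m)/2$ elements. By (7) and Okada's theorem, its image under $\sigma_m\theta$ has rank at least $\varphi(m)/2$. Hence $\sigma_m\theta$ is injective on $\Lambda_0$.

The map $\alpha\mapsto-\alpha$ lifts $-\rho$. Conjugation by it induces an involution of $\Lambda$ compatible with $\iota$ on homology, and we call it $\iota$ too. By (5), $\theta\iota=-\theta$.

All the periods $D_f\theta(h)$ vanish. So the image of $h-\iota h$ in $H_1(X;\mathbb Z)$ pairs to zero with both eigenspaces of $\iota$ on $H^1(X;\mathbb R)$. Since $H_1(X;\mathbb Z)$ is torsion-free, $h-\iota h\in\Lambda_0$. Moreover,
$$\sigma_m\theta(h-\iota h)=2\sigma_m\theta(h)=0.$$
Therefore $h=\iota h$.

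By Lemma 6, $h=y+\iota y+k\omega$ for some $y\in\Lambda$ and $k\in\mathbb Z$. Then $\theta(h)=-ko$. Applying $\sigma_m$ gives $k=0$. ∎

## 6. Cancellation

In this section all sets are bounded rational polyhedral subsets of the plane. Call a set *full* if the closure of its interior contains a point of every denominator.

Write $A\approx B$ if $A$ and $B$ are rationally equidecomposable after deleting finitely many rational points. Write $A\preceq B$ if $A\approx B'$ for some $B'\subset B$. The relation $\approx$ preserves area and fullness.

**Lemma 7.** *Let $U$ and $U'$ be full.*

(a) *There are disjoint full sets $V\subset U$ and $V'\subset U'$. Consequently, $U$ contains any finite number of disjoint full sets of arbitrarily small total area.*

(b) *Every rational point has a neighbourhood $V$ with $V\preceq U$.*

(c) *If $\operatorname{area}C<\frac12\operatorname{area}U$, then $C\preceq U$.*

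*Proof.* (a) Choose a rational segment in the interior of $U$ that lies on a line through the origin. It contains points of all large denominators. Indeed, an interval of length $\eta$ contains $\eta\varphi(k)$ reduced fractions of denominator $k$, up to an error bounded by the number of divisors of $k$.

For each remaining denominator, choose a rational segment that starts at a point of that denominator and otherwise lies in the interior of $U$. Do the same for $U'$.

Let $F$ be the product of rational affine equations of the distinct lines spanned by all these segments. Then $F$ changes sign across each segment. So $U\cap\{F>0\}$ and $U'\cap\{F<0\}$ are full. For the second statement, take $U'=U$ and iterate.

(b) Move the point $x$ by $G$ so that $U$ contains a small open sector at $x$ of angle less than $\pi$. Choose four rational rays in this sector. Cut the plane into quadrants by two rational lines through $x$, one between the middle two rays and one missing the sector.

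Each closed quadrant can be assigned its own ray, whose line it meets only at $x$. The group $G$ contains a nontrivial unipotent map fixing that line pointwise. A large positive or negative power of this map moves the quadrant into an arbitrarily narrow sector around the ray. The four maps together embed a small punctured neighbourhood of $x$ in $U$.

(c) We use the two-direction device of [LTT, Lemma 4.1]. Set aside a full set $U_0\subset U$ of very small area. Cover $C$ by the closed squares of a fine rational grid. By the area hypothesis, we can assign to each such square $S$ two slightly larger open squares $J,J'\subset U\setminus U_0$, with all the assigned squares disjoint.

Choose independent primitive vectors $w,w'$ and open rational intervals $I,I'$ such that $S+Iw\subset J$ and $S+I'w'\subset J'$. For $k,l\in\mathbb Z$, the map
$$y\mapsto y+\bigl(k\det(w,y)+l\bigr)w$$
lies in $G$. It sends the part of $S$ in the open strip $\{y:k\det(w,y)+l\in I\}$ into $J$.

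A point $y$ lies in such a strip unless $\det(w,y)$ is rational with denominator at most $1/|I|$. The same holds for $w'$. So the strips of the two kinds cover $S$, except for finitely many rational points. By (a) and (b), small open neighbourhoods of the exceptional points of all the squares embed disjointly in $U_0$, up to finite sets.

The rest of $S$ is compact, so finitely many strips cover it. List these strips with those for $w$ first, and move each point by the map of the first strip containing it. Among the points moved along $w$, the displacement depends only on $\det(w,y)$, which the move preserves. The map is therefore injective on those points. The same holds for $w'$, and $J\cap J'=\emptyset$. ∎

**Proposition 8.** *Full sets $A$ and $B$ with $[A]=[B]$ in $K$ are rationally equidecomposable.*

*Proof.* We use Zylev's exchange argument [Zy]. The group $K$ is the group completion of the monoid of rational equidecomposability classes. Hence $A\sqcup C\approx B\sqcup C$ for some $C$.

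Let $a$ be the common area of $A$ and $B$. By cutting up $C$ and cancelling one piece at a time, we may assume that $\operatorname{area}C<a/6$. Up to finite sets, write
$$E=A\sqcup C=B'\sqcup C',\qquad B'\approx B,\quad C'\approx C.$$

By Lemma 7(a), choose disjoint full sets $A_0\subset A$ and $B_0\subset B'$, each of area less than $a/3$. Enlarge $A_0$ inside $A\setminus B_0$ to a set $A_1$ of area between $a/3$ and $a/2$. Then $B'\setminus A_1$ is full and has area at least $a/2$.

Lemma 7(c) gives copies $C_1\subset A_1$ and $C_2\subset B'\setminus A_1$ of $C$. Consecutive members of the sequence $C,C_1,C_2,C'$ are disjoint, so they can be exchanged inside $E$. Thus
$$A=E\setminus C\approx E\setminus C_1\approx E\setminus C_2\approx E\setminus C'\approx B.$$

Since $[A]=[B]$, the two sets contain equally many points of each denominator. The finite sets deleted from them therefore do too, and they can be matched by elements of $G$. ∎

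## 7. Proofs of Theorems B and C

**Lemma 9.** *A PIP $P$ is full, and its class in $\overline K$ lies in $M$.*

*Proof.* By reciprocity, the boundary of $tP$ contains $\operatorname{ehr}_P(t)-\operatorname{ehr}_P(-t)=bt$ lattice points, for a constant $b$ (compare [MW]). Let $d$ be the denominator of $P$. Taking $t=d$ shows that $b$ is the sum of the lattice lengths of the edges, so $b>0$. By Möbius inversion, $\partial P$ has $b\varphi(k)$ points of denominator $k$. Hence $P$ is full and contains a lattice point $p$.

Now let $t\to\infty$ with $t\equiv1\pmod d$. An edge whose line misses $\mathbb Z^2$ contributes no lattice point to $t\,\partial P$. Every other edge contributes $t$ times its lattice length, plus $O(1)$. Since the total is $bt$, every edge line contains lattice points.

Triangulate $P$ by coning from $p$. The triangles $\operatorname{conv}(p,y,y')$ meet in $p$ or in segments from $p$, whose classes lie in $M$. For each triangle, choose a lattice point $q$ on the line $yy'$ beyond $y'$. Then
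$$[p,y,y']=[p,y,q]-[p,y',q]+[p,y']\in M.\qquad∎$$

**Proof of Theorem B.** The conditions are necessary by Proposition 1.

For sufficiency, let $\Delta_j$ be the relatively open standard $j$-simplex. Integral polygons have unimodular triangulations, so the kernel of $K\to\overline K$ is generated by $[\Delta_0],[\Delta_1],[\Delta_2]$. Their Ehrhart polynomials $1$, $t-1$ and $\binom{t-1}2$ are linearly independent.

(1) Suppose that every $D_f(P)$ vanishes. By Lemma 9 and Proposition 5, $[P]=\sum k_j[\Delta_j]$ in $K$ for some integers $k_j$. Comparing Ehrhart polynomials gives
$$k_0=\operatorname{ehr}_P(1),\qquad k_1=\operatorname{ehr}_P(2)-\operatorname{ehr}_P(1),\qquad k_2=2\operatorname{area}P.$$
The first two numbers count the points of $P$ of denominators 1 and 2, and the third is positive. So a disjoint union of $k_j$ copies of each $\Delta_j$ is a full integral complex with the same class as $P$. Proposition 8 gives the equidecomposition.

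(2) In the same way, $[P]-[Q]$ is an integer combination of the $[\Delta_j]$. Its Ehrhart polynomial is zero, so $[P]=[Q]$ in $K$. Proposition 8 applies again. ∎

**End of the proof of Theorem C.** If $d\le10$ or $d=12$, then $\mathcal S_m=0$ for every $m\mid d$. So every $D_f$ vanishes on every polygon of denominator $d$, and Theorem B proves the conjecture for these PIPs. For every other $d$ we have $\mathcal S_d\neq0$, and Section 4 gives a counterexample of denominator $d$. ∎

The completeness of the invariants is proved here only in the plane. We make no such claim for $n\ge3$.
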